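\documentclass{amsart}
\usepackage{amsfonts}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}{Fact}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ty}{\widetilde{y}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Der}{\mathrm{Der}}
\newcommand{\ord}{\mathrm{ord}}

\begin{document}

\title[Locally finite elements and conjugacy classes]
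{Topological properties of locally finite elements and semisimple
conjugacy classes in groups of polynomial automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Polynomial automorphism, ind-group, conjugacy class,
locally nilpotent derivation, valued difference field.}

\subjclass[2020]{14R10; 14R20; 22E65; 13N15; 12J10.}

\begin{abstract}
We prove that if the iterates of a polynomial automorphism of
$\CC^n$ of degree $d$ have bounded degree, then there is a bound
depending only on $n$ and $d$. Hence the locally finite elements form
a closed subset of $\Aut(\A^n)$ in every dimension. We deduce that the
closure of a semisimple conjugacy class consists of semisimple
elements, and that an automorphism of $\CC^3$ whose order is a prime,
large in terms of its degree, is linearizable. For every irreducible
affine variety we also prove that the unipotent automorphisms, the
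locally finite derivations, and the locally nilpotent derivations form
closed sets.
\end{abstract}

\maketitle

\section{Introduction}

In finite dimensional groups, the topology of conjugacy classes is
largely governed by the polynomial equations that their elements
satisfy. Two instances are the following (see \cite{Bo} for the first
and An \cite{An} for the second).

\begin{fact}\label{F:algebraic}
In a complex linear algebraic group, each semisimple conjugacy class
is closed, and so is the set of unipotent elements. In its Lie
algebra, each semisimple adjoint orbit is closed, and so is the set of
nilpotent elements.
\end{fact}

\begin{fact}\label{F:An}
In a connected Lie group, the conjugacy class of $g$ is closed
whenever $\Ad(g)$ is semisimple. In its Lie algebra, the adjoint orbit
of $\xi$ is closed whenever $\ad(\xi)$ is semisimple.
\end{fact}

An's proof begins by placing the image of the class under a
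representation in the zero set of a polynomial without multiple roots.
Vanishing polynomials were also used by Furter and Maubach \cite{FM2}
in an infinite dimensional group, namely the group of polynomial
automorphisms of the plane. The terms in their result are recalled
below.

\begin{fact}\label{F:plane}
In $\Aut(\A^2)$, each semisimple conjugacy class is closed, and so are
the set of unipotent elements and the set of locally finite elements.
\end{fact}

For $\Aut(\A^n)$ with $n\geq3$, such arguments have been blocked by
the lack of a uniform Cayley--Hamilton theorem. When an automorphism
has a vanishing polynomial, no bound was known for the least degree of
such a polynomial in terms of $n$ and the degree of the automorphism.
Our aim is to prove that a bound exists, together with its analogue
for vector fields, and to apply it to conjugacy classes.

We work over $\CC$. Let $X$ be an irreducible affine variety, and fix
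generators $x_1,\dots,x_q$ of $R=\OO(X)$; for $X=\A^n$ we take the
coordinates. Let $R_d$ be the span of the monomials of degree at most
$d$ in the $x_j$, and let $\Der(X)$ be the Lie algebra of derivations
of $R$. An automorphism $g$ of $X$ acts on $R$ by $g^*$, and the
following notions are applied to $g$ through $g^*$.

Let $\delta$ be an algebra endomorphism or a derivation of $R$. Its
\emph{degree} is the least $d$ such that $\delta x_j\in R_d$ for all
$j$. For $f\in\CC[T]$ we write $f(\delta)=0$ if $f(\delta)x_j=0$ for
all $j$. We call $\delta$ \emph{locally finite} if $R$ is a union of
finite dimensional $\delta$-stable subspaces. This holds if and only
if all $\delta^kx_j$ lie in a single $R_N$, and if and only if
$f(\delta)=0$ for some $f\neq0$. We call $\delta$ \emph{semisimple} if
$f$ can be chosen without multiple roots. An automorphism is
\emph{unipotent} if $f$ can be chosen to be a power of $T-1$, and a
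derivation is \emph{locally nilpotent} if $f$ can be chosen to be a
power of $T$. A subset of $\Aut(X)$ or $\Der(X)$ is \emph{closed} if,
for each $d$, it meets the variety of elements of degree at most $d$
in a Zariski closed set (see \cite{FK}).

We prove two main theorems.

\begin{theorem}\label{T:main1}
Let $n\geq1$, and let $X$ be an irreducible affine variety. Then\\
(i) For every $d$ there is $N=N(n,d)$ such that $\deg g^k\leq N$ for
all $k\in\ZZ$ and all locally finite $g\in\Aut(\A^n)$ of degree at
most $d$. The locally finite elements form a closed subset of
$\Aut(\A^n)$;\\
(ii) The unipotent elements form a closed subset of $\Aut(X)$;\\
(iii) The locally finite derivations and the locally nilpotent
derivations form closed subsets of $\Der(X)$. For every $d$ there is
$N$ such that a derivation $\delta$ of degree at most $d$ is locally
nilpotent if and only if $\delta^Nx_1=\dots=\delta^Nx_q=0$.
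\end{theorem}

\begin{theorem}\label{T:main2}
Let $C$ be the conjugacy class of a semisimple element $g$ of
$\Aut(\A^n)$, and let $\overline{C}$ be its closure. Then\\
(i) For every $d$ there is a polynomial $f$ without multiple roots
such that $f(h)=0$ for all $h\in\overline{C}$ of degree at most $d$.
In particular, $\overline{C}$ consists of semisimple elements;\\
(ii) $\overline{C}\cap GL_n(\CC)$ is a nonempty finite union of
conjugacy classes of $GL_n(\CC)$, namely those of the differentials of
$g$ at its fixed points;\\
(iii) If $g$ is diagonal and fixes no nonconstant monomial, then $C$
is closed.\\
The analogous statements hold for the $\Aut(\A^n)$-orbit of a
semisimple derivation.
\end{theorem}

Theorem \ref{T:main1} also bears on the linearization problem.

\begin{corollary}\label{C:main}
For all $n$ and $d$ there is $m=m(n,d)\geq1$ with the following
properties.\\
(i) If $g\in\Aut(\A^n)$ is locally finite of degree at most $d$, then
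$g^m$ lies in a connected algebraic subgroup of $\Aut(\A^n)$, and in a
torus if $g$ is semisimple;\\
(ii) Every automorphism of $\A^3$ of degree at most $d$ and of finite
order prime to $m(3,d)$ is linearizable.
\end{corollary}

For the plane, Theorem \ref{T:main1} is known from \cite{Fu,FM2} for
automorphisms and from work of van den Essen for derivations; see
\cite{E}, which discusses the problem of recognizing locally nilpotent
and locally finite derivations in more variables. In arbitrary
dimension the closest results are those of Furter and Kraft \cite{FK}.
They show that the locally finite elements and the unipotent elements
of $\Aut(\A^n)$ are \emph{weakly closed}, and that the weak closure of
a semisimple class consists of semisimple elements. They obtain
closedness only for $n=2$. Here a set is weakly closed if it contains
the closure of each constructible subset. This does not exclude a
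curve on which the locally finite elements form a countably infinite
set.

Such curves do occur among birational maps (see Blanc \cite{Bl}). For
example,
$$(x,y)\longmapsto\bigl(x+1,\;y(x+a)/x\bigr)$$
has iterates of bounded degree exactly when $a\in\ZZ$. So Theorem
\ref{T:main1} has no analogue for Cremona groups. In $\Aut(\A^2)$
these curves are excluded by the amalgamated product structure, which
is not available for $n\geq3$.

Theorem \ref{T:main2} cannot be strengthened to the closedness of all
semisimple classes. By \cite{O} there is a variety $W\not\cong\A^4$
with $W\times\A^1\cong\A^5$. The involution $(w,t)\mapsto(w,-t)$ is
not linearizable, so its class is not closed, by item (ii). We do not
decide whether every diagonal class is closed. Our constants are not
effective, and for a general $X$ we obtain the degree bound of Theorem
\ref{T:main1}(i) only when the algebraic groups generated by the
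elements $g$ have boundedly many components.

The proofs measure functions by their poles at infinity. By a
\emph{discrete valuation} we mean a valuation with value group $\ZZ$
which is trivial on $\CC$. If $\delta$ is an automorphism or a
derivation of $R$, a discrete valuation $v$ of $\CC(X)$ is called
\emph{$\delta$-stable} if $v(\delta f)\geq v(f)$ for all $f\in\CC(X)$.
For an automorphism this just means that $v$ is invariant. A finite
set $\Sigma$ of discrete valuations is called \emph{bounding} if
$$V(\Sigma,M)=\{f\in R\mid v(f)\geq-M\text{ for all }v\in\Sigma\}$$
is finite dimensional for every $M$. A bounding set of $\delta$-stable
valuations clearly forces $\delta$ to be locally finite. Our central
result says that this conclusion is uniform in families, however the
valuations depend on the parameter.

\begin{theorem}\label{T:main3}
Let $S$ be an irreducible affine variety, and let $\delta$ be an
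$\OO(S)$-algebra endomorphism or an $\OO(S)$-linear derivation of
$\OO(S)\otimes R$. Suppose that for a Zariski dense set of $s\in S$,
the specialization $\delta_s$ is an automorphism (respectively, a
derivation) admitting a bounding set of $\delta_s$-stable valuations.
Then there is $N$ such that $\delta_s^kx_j\in R_N$ for all $s\in S$,
all $k\geq0$, and all $j$.
\end{theorem}

Bounding sets are easy to find for elements of connected algebraic
groups. An element of large finite order, however, may permute the
divisors at infinity in long cycles. This is dealt with by a second
result.

\begin{theorem}\label{T:main4}
For every locally finite $g\in\Aut(\A^n)$ there is a bounding set of
valuations, each of which is invariant under $g^{n!}$.
\end{theorem}

The paper is arranged as follows. Section 2 proves Theorem
\ref{T:main3}. A $\delta_s$-stable valuation gives a solution of a
difference or differential equation in a valued field. We show that
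for suitable $s$ every such solution deforms formally with the
parameter, with no growth of its poles. The argument is modelled on
the Ax--Kochen--Ershov embedding technique for valued fields with an
operator, due to Scanlon \cite{Sc}, B\'elair--Macintyre--Scanlon
\cite{BMS}, and Azgin--van den Dries \cite{AD}, and it uses the
dominant degree of \cite{ADH}. We extend deformations where these
authors extend embeddings, and we give all the details.

Section 3 proves Theorem \ref{T:main4}. The equivariant minimal model
program produces a tower of Mori fiber spaces, each with at most $n$
horizontal divisors at infinity. These divisors are lifted to $\A^n$
by the Lefschetz fixed point formula and a theorem of de Fernex,
Koll\'ar, and Xu \cite{dFKX}.

Theorem \ref{T:main1} and Corollary \ref{C:main} are deduced in
Section 4. Section 5 proves Theorem \ref{T:main2} by the method of
vanishing polynomials, as in \cite{An,FM1,FM2}.

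\section{Deformations of stable valuations}

This section is devoted to Theorem \ref{T:main3}. All rings are
commutative and contain $\QQ$. A \emph{$\delta$-ring} is a ring with
an operator $\delta$, which is either always a ring endomorphism (the
\emph{difference case}) or always a derivation (the \emph{differential
case}). An element $c$ is \emph{constant} if $\delta c=c$ in the first
case and $\delta c=0$ in the second. In both cases
$\delta(cx)=c\,\delta x$.

A \emph{$\delta$-polynomial} over $E$ is an element $P$ of
$E[Y]=E[Y_0,Y_1,\dots]$. We write $P(y)=P(y,\delta y,\dots)$ and
$\partial_jP=\partial P/\partial Y_j$. If $P\notin E$, its
\emph{order} is the largest $r$ such that $Y_r$ occurs in $P$, and its
\emph{complexity} is $(r,\deg_{Y_r}P,\deg P)$. Complexities are well
ordered lexicographically, and nonzero elements of $E$ are given the
least complexity. A nonzero $\partial_jP$ has smaller complexity than
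$P$. If $\theta$ is a homomorphism defined on $E$, then $P^\theta$ is
obtained by applying $\theta$ to the coefficients.

A $\delta$-field $\kappa$ is \emph{linearly surjective} if
$\sum a_j\delta^j:\kappa\to\kappa$ is surjective whenever
$a_0,\dots,a_r\in\kappa$ are not all zero. A $\delta$-field
$K\supset\CC$, in which $\CC$ consists of constants, is called
\emph{admissible} if it is complete for a discrete valuation $v$
satisfying $v(\delta x)\geq v(x)$, its residue field is linearly
surjective, and it has a constant uniformizer $\eps$.

\begin{lemma}\label{L:embedding}
Let $\delta$ be an automorphism or a derivation of $R$, and let $v$ be
a $\delta$-stable valuation. Then $(\CC(X),v,\delta)$ embeds in an
admissible field.
\end{lemma}

\begin{proof}
First, every $\delta$-field $\kappa_0$ has a linearly surjective
extension. By transfinite iteration it suffices to solve one equation
$\sum_{j\leq r}a_j\delta^jy=b$ with $a_r\neq0$. In the difference case
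we may assume that $\delta$ is bijective, by passing to a direct
limit, and then that $a_0\neq0$. Now adjoin indeterminates
$y_0,\dots,y_{r-1}$, define $y_r$ by $\sum a_jy_j=b$, and put
$\delta y_j=y_{j+1}$ for $j<r$. This defines a derivation,
respectively an automorphism, of $\kappa_0(y_0,\dots,y_{r-1})$.

Write the completion of $\CC(X)$ as $\kappa_0((\pi))$ with
$\CC\subset\kappa_0$. The operator extends by continuity and induces
an operator on the residue field. We have $\delta\pi=u\pi$ with
$u\in\kappa_0[[\pi]]$, and $u$ is a unit in the difference case. Put
$\Lambda w=u\,\delta w-w$ in the difference case and
$\Lambda w=\delta w+uw$ in the differential case. Thus $w\pi$ is
constant if and only if $\Lambda w=0$. Adjoin to the residue field an
indeterminate solving the reduction of $\Lambda w=0$, and then pass to
a linearly surjective extension $(\kappa,\overline\delta)$.

We extend $\delta:\kappa_0\to\kappa[[\pi]]$ to a homomorphism,
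respectively a derivation, $\kappa\to\kappa[[\pi]]$ with reduction
$\overline\delta$. To do so, let it agree with $\overline\delta$ on a
transcendence basis of $\kappa/\kappa_0$. For the remaining algebraic
extension use Hensel's lemma, respectively the unique extension of
derivations. By continuity we get an operator on $K=\kappa((\pi))$
which extends $\delta$ and satisfies $v(\delta x)\geq v(x)$.

Finally, $\pi^{-e}\Lambda(\pi^ez)$ equals $u^{e+1}\delta z-z$,
respectively $\delta z+(e+1)uz$. The reductions of these operators are
surjective on $\kappa$. So the nonzero residual solution of
$\Lambda w=0$ lifts, by successive approximation, to a unit $w$ with
$\Lambda w=0$. Take $\eps=w\pi$.
\end{proof}

Let $K_i$ $(i\in\NN)$ be admissible fields with valuation rings $O_i$
and constant uniformizers $\eps_i$. Let $\delta$ act coefficientwise
on $K_i[[\tau]]$. Fix a nonprincipal ultrafilter $\mathcal U$ on
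$\NN$, and form the ultraproducts
$$K=\prod_{\mathcal U}K_i,\qquad
A=\prod_{\mathcal U}O_i[[\tau]],\qquad
B=\prod_{\mathcal U}K_i[[\tau]].$$
Then $K$ is a henselian valued field of residue characteristic zero.
We denote its valuation by $v$, its valuation ring by $O$, and its
maximal ideal by $\mm$. For $\gamma=(\gamma_i)$ in the value group,
$\eps^\gamma=(\eps_i^{\gamma_i})$ is a constant of value $\gamma$. For
a subfield $E\subset K$ we write $O_E=O\cap E$, and $\kappa_E$ for the
residue field.

The ring $B$ contains $K$ and $A$. It is a henselian local ring with
maximal ideal $\tau B$ and residue field $K$. Put $I=\tau A$. Then
$A=O\oplus I$, $\delta I\subset I$, and $1+I$ is a multiplicative
group.

\begin{lemma}\label{L:Hensel}
With this notation, we have\\
(i) Let $P\in O[Y]$ and $y\in O$. If $P(y)\in\mm$ and some
$\partial_jP(y)$ is a unit, then $P$ has a zero $y'$ with
$v(y'-y)\geq v(P(y))$;\\
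(ii) Let $P\in A[Y]$ and $y\in O$. If $P(y)\in I$ and some
$\partial_jP(y)$ is a unit of $A$, then $P$ has a zero in $y+I$;\\
(iii) A countable system of conditions on $z\in B$ of the forms
$P(z)=0$ and $z\in b+cI$, where $P\in B[Y]$ and $b,c\in B$, has a
solution if every finite subsystem does.
\end{lemma}

\begin{proof}
It suffices to prove (i) and (ii) in each factor. If
$v(P(y))=e\geq1$ and $z\in O_i$, then
$$P(y+\eps_i^ez)\equiv P(y)+\eps_i^e\sum_j\partial_jP(y)\,\delta^jz
\pmod{\eps_i^{e+1}}.$$
By linear surjectivity we can choose $z$ so that the right side is
zero modulo $\eps_i^{e+1}$. Iteration proves (i). The same process
shows that $\sum a_j\delta^j$ is surjective on $O_i$ if
$\min v(a_j)=0$.

For (ii), seek a zero $y+\sum_{k\geq1}z_k\tau^k$ with $z_k\in O_i$.
Once $z_1,\dots,z_{k-1}$ are known, the coefficient of $\tau^k$ gives
an equation $\sum a_j\delta^jz_k=b_k$, where $b_k\in O_i$ and $a_j$ is
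the constant term of $\partial_jP(y)$. We have just seen that it is
solvable.

Item (iii) follows from the countable saturation of ultraproducts.
\end{proof}

A \emph{deformation} of a subfield $E\subset K$ is a ring homomorphism
$\theta:E\to B$ such that
$$\theta(x)\in x(1+I)\quad\text{for all }x\in E.$$
In particular $\theta(x)\in x+I$ for $x\in O_E$. It is a
\emph{$\delta$-deformation} if $\delta E\subset E$ and
$\theta\delta=\delta\theta$. We shall use the following observation on
finite sums $z=\sum z_j$ in $K$:
\begin{equation}\label{E:sum}
v(z)=\min_jv(z_j),\quad \widetilde z_j\in z_j(1+I)
\quad\Longrightarrow\quad \sum_j\widetilde z_j\in z(1+I).
\end{equation}

\begin{lemma}\label{L:algebraic}
A deformation $\theta$ of $E$ extends to a deformation of the
algebraic closure $E'$ of $E$ in $K$.
\end{lemma}

\begin{proof}
Since $B$ is henselian, $\theta$ extends uniquely to a homomorphism
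$\theta:E'\to B$ with $\theta(x)\equiv x$ modulo $\tau B$. By Zorn's
lemma we may assume that $E$ is a maximal subfield of $E'$ on which
$\theta$ is a deformation. Note that
\begin{equation}\label{E:etale}
x\in O,\ P\in O_E[T],\ P(x)=0,\ P'(x)\notin\mm
\quad\Longrightarrow\quad\theta(x)\in x+I.
\end{equation}
Indeed, $P^\theta$ has a zero in $x+I$ by Lemma \ref{L:Hensel}(ii),
and has only one zero in $x+\tau B$.

The henselization $E^h$ of $E$ is contained in $E'$. By the local
structure of \'etale algebras, every unit of $O_{E^h}$ has the form
$Q_1(x)/Q_2(x)$, with $x$ as in \eqref{E:etale}, $Q_1,Q_2\in O_E[T]$,
and $Q_2(x)$ a unit. Every element of $E^h$ is the product of such a
unit and an element of $E$. So $\theta$ is a deformation of $E^h$, and
$E$ is henselian by maximality.

Suppose $\eta\in\kappa_{E'}$ has degree $e>1$ over $\kappa_E$. Lift
its minimal polynomial to a monic $P\in O_E[T]$, and lift $\eta$ to a
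zero $x\in O$ of $P$. Then $v(\sum_{j<e}a_jx^j)=\min v(a_j)$ for
$a_j\in E$. By \eqref{E:sum} and \eqref{E:etale}, $\theta$ is a
deformation of $E(x)$, a contradiction. So $\kappa_{E'}=\kappa_E$.

Suppose $x\in E'$ and $v(x)$ has order $e>1$ modulo $v(E^\times)$.
Then $x^e=cu$ with $c\in E$ and $u\in1+\mm$. Dividing $x$ by an $e$-th
root of $u$, which exists in $E'$, we may assume $x^e=c$. Now
$\theta(x)/x$ is the unique $e$-th root of $\theta(c)/c$ in
$1+\tau B$, so it lies in $1+I$. The nonzero terms of
$\sum_{j<e}a_jx^j$ have distinct values. By \eqref{E:sum}, $\theta$ is
a deformation of $E(x)$, again a contradiction.

Thus $E'/E$ is immediate. A henselian field of residue characteristic
zero has no proper immediate algebraic extension (see \cite{EP}).
Hence $E=E'$.
\end{proof}

\begin{lemma}\label{L:adjoin}
Let $\theta$ be a $\delta$-deformation of $E$, and let $y\in K$,
$\ty\in y+\tau B$. Consider the condition
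\begin{equation}\label{E:good}
Q(y)\neq0\quad\text{and}\quad Q^\theta(\ty)\in Q(y)(1+I)
\end{equation}
on $Q\in E[Y]$. Suppose that one of the following holds:\\
(i) Every nonzero $Q$ satisfies \eqref{E:good};\\
(ii) There is a nonzero $P\in E[Y]$ with $P(y)=0$ and
$P^\theta(\ty)=0$, and every nonzero $Q$ of smaller complexity than
$P$ satisfies \eqref{E:good}.\\
Then $\theta$ extends to a $\delta$-deformation of
$E(y,\delta y,\dots)$.
\end{lemma}

\begin{proof}
In case (i), put $\theta(\delta^jy)=\delta^j\ty$ for all $j$.

In case (ii), let $r$ be the order of $P$. The same formula for $j<r$
defines a deformation of $F=E(y,\dots,\delta^{r-1}y)$. By Lemma
\ref{L:algebraic} it extends to the algebraic closure $F'$ of $F$ in
$K$. Since $\partial_rP(y)\neq0$, the element $\delta^ry$ is a simple
zero of $P(y,\dots,\delta^{r-1}y,T)$, and so lies in $F'$. Both
$\theta(\delta^ry)$ and $\delta^r\ty$ are zeros of
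$P^\theta(\ty,\dots,\delta^{r-1}\ty,T)$ lifting it, so they are equal.

It follows that $\delta F\subset F'$, hence $\delta F'\subset F'$, and
that $\theta\delta=\delta\theta$ on $F$. In the difference case,
$\theta\delta$ and $\delta\theta$ are homomorphisms $F'\to B$ that
agree on $F$ and agree modulo $\tau B$. They coincide because simple
zeros lift uniquely. In the differential case,
$\theta\delta-\delta\theta$ is a derivation from $F'$ to $B$, viewed
as an $F'$-module through $\theta$. It vanishes on $F$, hence on $F'$.
\end{proof}

The next lemma is the heart of the argument.

\begin{lemma}\label{L:extension}
Let $E_0\subset K$ be a countable field of constants on which $v$ is
trivial, and let $y_1,\dots,y_q\in K$. Then every $\delta$-deformation
of $E_0$ extends to a $\delta$-deformation of a subfield containing
$y_1,\dots,y_q$.
\end{lemma}

\begin{proof}
By adjoining countably many elements countably many times, we find a
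countable $\delta$-subfield $L\subset K$ which contains $E_0$ and the
$y_j$, contains $\eps^\gamma$ for all $\gamma\in v(L^\times)$, and
satisfies Lemma \ref{L:Hensel}(i) with $O_L$ in place of $O$ and with
$y'\in L$. Extend the given deformation to
$E_1=E_0(\eps^\gamma:\gamma\in v(L^\times))$ by
$\theta(\eps^\gamma)=\eps^\gamma$. The $\eps^\gamma$ are linearly
independent over $E_0$, so this is well defined, and it is a
$\delta$-deformation by \eqref{E:sum}. By Zorn's lemma it has a
maximal extension to a $\delta$-deformation $\theta$ of a field
$E\subset L$. We prove $E=L$ in three steps.

\emph{Step (a).} We show that $\kappa_E=\kappa_L$. Suppose
$\eta\in\kappa_L\setminus\kappa_E$. If no nonzero $\delta$-polynomial
over $\kappa_E$ vanishes at $\eta$, let $y=\ty$ be any lift of $\eta$
to $O_L$. Otherwise choose such a polynomial $\overline P$ of least
complexity, and lift it to $P\in O_E[Y]$ with the same monomials. Some
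partial derivative of $\overline P$ is nonzero, and it does not vanish
at $\eta$. Hence $P$ has a zero $y\in O_L$ lifting $\eta$, and
$P^\theta$ has a zero $\ty\in y+I$ by Lemma \ref{L:Hensel}(ii).

Let $Q\in E[Y]$ be nonzero, and of smaller complexity than $P$ in the
second case. Scale $Q$ so that it lies in $O_E[Y]$ and has nonzero
reduction. Reduction does not increase complexity, so $Q(y)$ is a
unit. Since $Q^\theta(\ty)\in Q(y)+I$, condition \eqref{E:good} holds.
Now Lemma \ref{L:adjoin} contradicts the maximality of $E$.

\emph{Step (b).} Suppose $y\in L\setminus E$. By step (a) the
extension $L/E$ is immediate, so $\{v(y-a)\mid a\in E\}$ has no
largest element. We say that a statement holds for $a$ \emph{close to}
$y$ if there is $a_0\in E$ such that it holds for all $a\in E$ with
$v(y-a)>v(y-a_0)$. For $a\in E$ put
$$c_a=\eps^{v(y-a)},\qquad y_a=(y-a)/c_a.$$
For nonzero $Q\in E[Y]$ write
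$$Q(a+c_aY_0,\ \delta a+c_aY_1,\ \dots)=e_a(Q)\,Q_a,$$
where $e_a(Q)$ is a power of $\eps$ and $Q_a\in O_E[Y]$ has nonzero
reduction $\overline{Q}_a$. As $c_a$ is constant,
$Q(y)=e_a(Q)Q_a(y_a)$. Let $d_a(Q)$ be the total degree of
$\overline Q_a$, and let $\mu_a(Q)$ be its multiplicity at the
reduction of the point $(y_a,\delta y_a,\dots)$. We claim that
\begin{equation}\label{E:degree}
v(y-b)>v(y-a)\quad\Longrightarrow\quad
d_b(Q)\leq\mu_a(Q)\leq d_a(Q).
\end{equation}
Indeed, put $u=(b-a)/c_a\in y_a+\mm$ and $c=c_b/c_a\in\mm$. Then $Q_b$
is proportional to
$$Q_a(u+cY_0,\ \delta u+cY_1,\ \dots)
=\sum_\alpha q_\alpha c^{|\alpha|}Y^\alpha,$$
where all $q_\alpha$ lie in $O_E$ and some $q_\alpha$ with
$|\alpha|=\mu_a(Q)$ is a unit. No coefficient with $|\alpha|>\mu_a(Q)$
can have the least value. This gives the first inequality, and the
second is clear. Put $d(Q)=\min_ad_a(Q)$. By \eqref{E:degree},
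$d_a(Q)=\mu_a(Q)=d(Q)$ for $a$ close to $y$.

Consider the subsets
$$W_a=\theta(a)+c_a(y_a+I)=y+(\theta(a)-a)+c_aI$$
of $y+\tau B$. If $v(y-b)\geq v(y-a)$, then
$\theta(b-a)-(b-a)\in c_aI$, so $W_b\subset W_a$. Thus the $W_a$ form
a countable chain. Suppose $\ty$ lies in all of them, and $d(Q)=0$.
For $a$ close to $y$, $Q_a(y_a)$ is a unit, and
$$Q^\theta(\ty)=e_a(Q)\,Q_a^\theta\bigl((\ty-\theta(a))/c_a\bigr)
\in e_a(Q)\bigl(Q_a(y_a)+I\bigr).$$
Hence
\begin{equation}\label{E:zero}
\ty\in\bigcap_aW_a,\quad d(Q)=0\quad\Longrightarrow\quad
Q\text{ satisfies \eqref{E:good}}.
\end{equation}
The intersection is nonempty by Lemma \ref{L:Hensel}(iii). So if
$d(Q)=0$ for all $Q\neq0$, Lemma \ref{L:adjoin}(i) contradicts the
maximality of $E$.

\emph{Step (c).} In the remaining case, choose $P$ of least complexity
with $d(P)>0$, and let $a$ be close to $y$. If $\partial_jP\neq0$,
then $d(\partial_jP)=0$, and $\partial_j(P_a)$ is an $O_E$-multiple of
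$(\partial_jP)_a$. So all partial derivatives of $\overline P_a$ lie
in $\kappa_E$. As the residue characteristic is zero, it follows that
$d_a(P)=\mu_a(P)=1$. In other words,
\begin{equation}\label{E:position}
P_a(y_a)\in\mm,\qquad\min_jv\bigl(\partial_j(P_a)(y_a)\bigr)=0.
\end{equation}
Put $\lambda=\min_jv(\partial_jP(y))$, which does not depend on $a$.
Then \eqref{E:position} says that
$$v(P(y))>v(e_a(P))=v(y-a)+\lambda.$$
Applying Lemma \ref{L:Hensel}(i) in $L$ to one such $P_a$, we obtain
$y'\in L$ with $P(y')=0$ and $v(y'-y)\geq v(P(y))-\lambda$. Therefore
$v(y'-y)>v(y-a)$ for all $a$ close to $y$, and hence for all $a\in E$.
In particular $y'\notin E$. Replacing $y$ by $y'$ changes neither the
$c_a$, nor the $Q_a$, nor the reductions of the $y_a$. So we may
assume $P(y)=0$.

By \eqref{E:position} and Lemma \ref{L:Hensel}(ii), $P_a^\theta$ now
has a zero in $y_a+I$ for $a$ close to $y$. This means that $P^\theta$
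has a zero in $W_a$. By Lemma \ref{L:Hensel}(iii), it has a zero $\ty$
in $\bigcap_aW_a$. By \eqref{E:zero} and the choice of $P$, Lemma
\ref{L:adjoin}(ii) applies. This contradicts the maximality of $E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main3}]
Let $H_1,\dots,H_l$ generate the ideal of $X$ in $\A^q$, and write
$\delta x_j=G_j(x_1,\dots,x_q)$ with polynomials $G_j$ over $\OO(S)$.
Let $\Omega\subset\OO(S)$ be the $\QQ$-algebra generated by the
coefficients of all these polynomials, and let $t_1,t_2,\dots$ be its
nonzero elements. For each $i$, choose a smooth point $s_i\in S$ in
the given dense set at which $t_1,\dots,t_i$ do not vanish.

Choose also an injective $\CC$-algebra homomorphism
$\alpha_i:\OO(S)\to\CC[[\tau]]$ whose reduction modulo $\tau$ is
evaluation at $s_i$. For this it suffices to send local parameters at
$s_i$ to algebraically independent elements of $\tau\CC[[\tau]]$. Let
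$\delta_i$ be the operator on $\CC[[\tau]]\otimes R$ obtained from
$\delta$ by the base change $\alpha_i$.

Say that a $\delta_{s_i}$-stable valuation $v$ \emph{persists} if
there are an admissible extension $K_v$ of $(\CC(X),v,\delta_{s_i})$,
with valuation ring $O_v$ and constant uniformizer $\eps_v$, and a
$\CC[[\tau]]$-algebra homomorphism
$$\varphi_v:\CC[[\tau]]\otimes R\longrightarrow
O_v[[\tau]][\eps_v^{-1}]$$
such that $\varphi_v\delta_i=\delta\varphi_v$ and $\varphi_v(f)$ has
constant term $f$ for every $f\in R$.

We claim that for some $i$, all $\delta_{s_i}$-stable valuations
persist. Otherwise choose for each $i$ a valuation $v_i$ that does
not, and an admissible extension $K_i$ as in Lemma \ref{L:embedding}.
Form $K$, $A$, $B$ as above. By the choice of the $s_i$, the map
$\iota:\Omega\to K$, $t\mapsto(t(s_i))_i$, sends nonzero elements to
constant units of $O$. Let $E_0$ be the fraction field of
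$\iota(\Omega)$. The formula $\theta(\iota t)=(\alpha_i(t))_i$ defines
a $\delta$-deformation of $E_0$. Let $y_j\in K$ have $i$-th component
$x_j\in K_i$. Then
$$H_k(y_1,\dots,y_q)=0,\qquad \delta y_j=G_j^\iota(y_1,\dots,y_q).$$
Extend $\theta$ by Lemma \ref{L:extension}, write
$\theta(y_j)=(z_{ij})_i$, and apply $\theta$ to these finitely many
equations. For $\mathcal U$-almost all $i$ we get
$$H_k(z_{i1},\dots,z_{iq})=0,\quad
\delta z_{ij}=G_j^{\alpha_i}(z_{i1},\dots,z_{iq}),\quad
z_{ij}\in x_j(1+\tau O_i[[\tau]]).$$
For such an $i$, the map $x_j\mapsto z_{ij}$ shows that $v_i$
persists. This contradiction proves the claim.

Fix $i$ as in the claim and a bounding set $\Sigma$ of
$\delta_{s_i}$-stable valuations. Put
$$\mathcal N=\{f\in\CC[[\tau]]\otimes R\mid
\varphi_v(f)\in\eps_v^{-M}O_v[[\tau]]\text{ for all }v\in\Sigma\},$$
with $M$ so large that $x_1,\dots,x_q\in\mathcal N$. This is a
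$\delta_i$-stable $\CC[[\tau]]$-module. Its image under $\tau\mapsto0$
lies in $V(\Sigma,M)$, and $\tau f\in\mathcal N$ implies
$f\in\mathcal N$. So for each $e$, the module
$\mathcal N\cap(\CC[[\tau]]\otimes R_e)$ is a direct summand of
$\CC[[\tau]]\otimes R_e$, and its rank is at most $\dim V(\Sigma,M)$.
Thus $\mathcal N$ spans a finite dimensional subspace of
$\CC((\tau))\otimes R$, and hence
$\mathcal N\subset\CC[[\tau]]\otimes R_N$ for some $N$. In particular,
all $\delta_i^kx_j$ lie in $\CC[[\tau]]\otimes R_N$. Since $\alpha_i$
is injective, all $\delta^kx_j$ lie in $\OO(S)\otimes R_N$.
\end{proof}

\section{Existence of bounding sets}

Let $V\subset R$ be a finite dimensional subspace containing the
$x_j$. The automorphisms of $X$ preserving $V$ form a linear algebraic
group $G_V$ acting on $X$. A locally finite automorphism $g$ lies in
some $G_V$. The closure $G(g)$ of $\langle g\rangle$ in $G_V$ is a
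commutative algebraic group, independent of $V$. It is connected if
$g$ is unipotent. A locally finite derivation $\delta$ preserves some
$V$. Then $\exp(t\delta)$ preserves $V$ for all $t\in\CC$, so $\delta$
comes from the Lie algebra of $G_V$.

Let $G$ be a linear algebraic group acting on $X$, and let
$F\supset\CC$ be a $G$-stable subfield of $\CC(X)$. A \emph{$G$-model}
of $F$ is a normal projective variety $Z$ with a regular $G$-action
and an equivariant identification $\CC(Z)=F$. A valuation of $F$ is
\emph{divisorial} if it equals $\ord_P$ for a prime divisor $P$ on
some normal variety with function field $F$.

\begin{lemma}\label{L:connected}
The field $\CC(X)$ has a $G$-model. If $G$ is connected, there is a
bounding set of valuations, each of which is stable under all elements
of $G$ and of its Lie algebra.
\end{lemma}

\begin{proof}
Embed $X$ equivariantly as a closed subvariety of a representation
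$W$, and let $Z$ be the normalization of its closure in
$\PP(W\oplus\CC)$. This is a $G$-model. Let $P_1,\dots,P_r$ be the
prime divisors of $Z$ lying over the hyperplane at infinity, and let
$\Sigma=\{\ord_{P_j}\}$. Then
$V(\Sigma,M)\subset H^0(Z,\OO_Z(M\sum P_j))$, so $\Sigma$ is bounding.
If $G$ is connected, it preserves each $P_j$. So $G$ and its Lie
algebra preserve the local ring of $P_j$ and its maximal ideal, which
gives stability.
\end{proof}

For the rest of this section, $X=\A^n$ and $G=G(g)$ for a locally
finite $g$. Since the identity component $G^0$ is divisible,
$G=G^0\times\Phi$ with $\Phi$ finite. We use equivariant resolution of
singularities \cite{Ko} freely. In particular, given a $G$-model and a
finite $G$-stable set of divisorial valuations, there is a smooth
$G$-model dominating it on which they all appear as prime divisors. It
is obtained by blowing up the product of the valuation ideals
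$\{f\mid v(f)\geq e\}$, for sufficiently divisible $e$, and resolving.

We need three results of birational geometry, with the terminology of
\cite{KM}.

\begin{fact}\label{F:MMP}
Let $Z$ be a smooth projective $G$-variety, and let $\Delta$ be a
reduced $G$-stable simple normal crossing divisor such that
$K_Z+\Delta$ is not pseudoeffective. Then there are $G$-equivariant
maps $Z\dashrightarrow Y\to Z'$ of normal projective $G$-varieties as
follows. The first is birational, and every prime divisor of $Y$ is
the transform of one of $Z$. The second is surjective with connected
fibers of positive dimension. If $\Delta_Y$ is the pushforward of
$\Delta$, then $(Y,\Delta_Y)$ is dlt and $-(K_Y+\Delta_Y)$ is ample
over $Z'$.
\end{fact}

This is the outcome of the $\Phi$-equivariant minimal model program
with scaling of an ample divisor; see \cite[Corollary 1.3.3]{BCHM} and
\cite{Pr}. As usual, the reduced boundary is handled by perturbing it
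with the ample divisor. Every step is also $G^0$-equivariant, by
Blanchard's lemma for contractions and by the uniqueness of flips.

\begin{fact}\label{F:Fano}
Let $(Y,\Delta)$ be a projective dlt pair with $\Delta$ reduced and
$-(K_Y+\Delta)$ ample. Then $Y$ is rationally connected, and $\Delta$
has at most $\dim Y$ components.
\end{fact}

The first assertion is Zhang's theorem \cite{Zh}, applied to a klt
perturbation of the pair. The second is also known, and we recall the
reason. By \cite[Theorems 8.1 and 9.1]{Fj}, the ideal sheaf of any
union of log canonical centers has vanishing $H^1$, so such a union is
connected, and the intersection of two centers is a union of centers.
Hence a minimal center lies on every component of $\Delta$. At its
generic point the pair has simple normal crossings, which gives the
bound.

\begin{fact}[{\cite[Theorem 4]{dFKX}}]\label{F:dual}
Consider a flat projective morphism from a smooth variety to a smooth
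curve, with rationally connected general fibers. If the support of a
fiber is a simple normal crossing divisor, then its dual complex is
contractible.
\end{fact}

\begin{lemma}\label{L:step}
Let $F\neq\CC$ be a subfield of $\CC(X)$ with a $G$-model. Then there
are a subfield $F'\subsetneq F$ with a $G$-model and a $G$-stable set
$\Sigma$ of at most $n$ divisorial valuations of $F$ such that\\
(i) $F'$ is algebraically closed in $F$, and the corresponding
fibration has rationally connected general fibers;\\
(ii) For every nonzero $h\in R$ and every $M$, the set
$$\{f\in F\cap h^{-1}R\mid v(f)\geq-M\text{ for all }v\in\Sigma\}$$
spans a finite dimensional vector space over $F'$.
\end{lemma}

\begin{proof}
For a prime divisor $D$ of $X$, the restriction of $\ord_D$ to $F$ is
either trivial or a positive multiple of a divisorial valuation. Call
the divisorial valuations obtained in this way \emph{interior}. They
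form a $G$-stable set.

Let $Z$ be a $G$-model of $F$. The map $\pi:X\dashrightarrow Z$ is a
flat morphism on a dense open set $U$. A prime divisor of $X$ meeting
$U$ dominates $Z$ or a prime divisor of $Z$, and each prime divisor of
$Z$ meeting the open set $\pi(U)$ is interior. Thus only finitely many
interior valuations fail to appear on $Z$, and only finitely many
prime divisors of $Z$ fail to be interior. Let $\Delta$ be the sum of
the latter. We first blow up so that all interior valuations appear,
and then take a log resolution, whose new divisors are not interior.
In this way we may assume that $Z$ is smooth, that all interior
valuations appear on $Z$, and that $\Delta$ has simple normal
crossings.

We claim that $K_Z+\Delta$ is not pseudoeffective. No prime divisor of
$X$ is mapped into $\Delta$. So there is an open set $W\subset\PP^n$,
with complement of codimension at least two, on which $\pi$ is a
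morphism and $\pi^{-1}(\Delta)$ is contained in the hyperplane at
infinity $H_\infty$. Put $r=\dim Z\geq1$. Pulling back logarithmic
forms gives a nonzero map
$$\pi^*\OO_Z(K_Z+\Delta)\longrightarrow
\Omega^r_{\PP^n}(\log H_\infty)|_W\cong\OO_W(-r)^{\oplus\binom nr}.$$
Hence $\pi^*\OO_Z(K_Z+\Delta)\cong\OO_W(a)$ with $a\leq-r<0$. Let $H$
be ample on $Z$, and write $\pi^*\OO_Z(H)\cong\OO_W(b)$. If
$K_Z+\Delta$ were pseudoeffective, then $k(K_Z+\Delta)+H$ would be big
for every $k>0$. Pulling back a nonzero section of a multiple would
give $ka+b\geq0$ for every $k>0$, which is absurd.

Now apply Fact \ref{F:MMP}. Put $F'=\CC(Z')$, and let $\Sigma$ consist
of the valuations of those components of $\Delta_Y$ which dominate
$Z'$. Fact \ref{F:Fano}, applied to a general fiber of $Y\to Z'$,
gives (i) and $|\Sigma|\leq n$.

A prime divisor $P$ of $Y$ outside $\Delta_Y$ is interior, say
$\ord_D|_F=e\cdot\ord_P$. For $f\in F\cap h^{-1}R$ we have
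$\ord_P(f)\geq-\ord_D(h)/e$, and this bound is zero for all but
finitely many $P$. So on the generic fiber of $Y\to Z'$, the poles of
the functions in (ii) are bounded by a fixed divisor. This fiber is
normal and projective over $F'$, and (ii) follows.
\end{proof}

\begin{lemma}\label{L:lift}
Let $F'\subset F$ be as in Lemma \ref{L:step}, and let $g'\in G$. Let
$v$ be a $g'$-invariant divisorial valuation of $F'$ with finite
$G$-orbit. Then there is a $g'$-invariant divisorial valuation of $F$
with finite $G$-orbit whose restriction to $F'$ is a positive multiple
of $v$.
\end{lemma}

\begin{proof}
Choose a morphism $p:Y\to Z'$ of smooth $G$-models of $F$ and $F'$
such that $v=\ord_P$ for a prime divisor $P\subset Z'$, and such that
$p^{-1}(G\cdot P)$ is a simple normal crossing divisor. The strata of
$p^{-1}(P)$ which dominate $P$ are the cells of a subcomplex $\DD$ of
the dual complex of $p^{-1}(P)$, and $g'$ acts on $\DD$.

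Choose a smooth dense open set $P^\circ\subset P$ over which these
strata are smooth and the other strata are empty. Let $z\in P^\circ$,
and restrict $p$ to a general germ of a smooth curve through $z$
transverse to $P$. The total space is smooth, the general fibers are
rationally connected, and the support of $p^{-1}(z)$ has simple normal
crossings. By Fact \ref{F:dual}, its dual complex $\DD_z$ is
contractible.

The group $\pi_1(P^\circ,z)$ acts on $\DD_z$ through a finite group,
and its orbits on cells correspond to the cells of $\DD$. The vertices
of a cell come from distinct components of $p^{-1}(P)$, so the
stabilizer of a cell fixes it pointwise. Thus $\DD$ is the quotient of
$\DD_z$ by a finite group, and has the rational homology of a point.

By the Lefschetz formula, $g'$ maps some cell of $\DD$ to itself. The
corresponding stratum is $g'$-stable, dominates $P$, and has finite
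$G$-orbit. The order of vanishing along this stratum is the required
valuation.
\end{proof}

The last lemma is a form of the classical Wronskian criterion.

\begin{lemma}\label{L:coefficients}
Let $F\supset\CC$ be algebraically closed in $\CC(X)$, and let
$e_1,\dots,e_r\in\CC(X)$ be linearly independent over $F$. Then there
are differential operators $\Theta_1,\dots,\Theta_r$ on $X$ with
rational coefficients such that $\Theta_j(\sum_if_ie_i)=f_j$ for all
$f_1,\dots,f_r\in F$.
\end{lemma}

\begin{proof}
Let $\mathcal A$ be the ring of operators generated by $\CC(X)$ and
the $F$-linear derivations of $\CC(X)$. The vectors
$(\Theta e_1,\dots,\Theta e_r)$, $\Theta\in\mathcal A$, form a
subspace of $\CC(X)^r$, and it suffices to show that this is the whole
space. Both this subspace and its annihilator are stable under the
$F$-linear derivations. If the annihilator is nonzero, choose in it a
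nonzero vector of minimal support, with one entry equal to $1$. By
minimality it is killed by all these derivations. So its entries lie
in $F$, contrary to the independence of the $e_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main4}]
By Lemmas \ref{L:connected} and \ref{L:step}, there is a tower
$$\CC(X)=F_0\supset F_1\supset\dots\supset F_t=\CC$$
with sets $\Sigma_i$ of valuations of $F_i$, for $i<t$, as in Lemma
\ref{L:step}. The tower is finite because the transcendence degree
drops at each step. Each $F_i$ is algebraically closed in $\CC(X)$.
Since $g$ permutes $\Sigma_i$ and $|\Sigma_i|\leq n$, every element of
$\Sigma_i$ is invariant under $g^{n!}$. Using Lemma \ref{L:lift}
repeatedly, lift each of them, up to a positive factor, to a
$g^{n!}$-invariant divisorial valuation of $\CC(X)$. Let $\Sigma$ be
the set of all these lifts.

We show by descending induction on $i$ that
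$$V_i(h,M)=\{f\in F_i\cap h^{-1}R\mid w(f)\geq-M
\text{ for all }w\in\Sigma\}$$
is finite dimensional over $\CC$, for all nonzero $h\in R$ and all
$M\geq0$. This is clear for $i=t$. For $i<t$, Lemma \ref{L:step}(ii)
shows that the $F_{i+1}$-span of $V_i(h,M)$ has a finite basis
$e_1,\dots,e_r$. Let $\Theta_j$ be given by Lemma
\ref{L:coefficients}. By the Leibniz rule there is a nonzero $h'\in R$
with $\Theta_j(h^{-1}R)\subset h'^{-1}R$ for all $j$. Writing the
$\Theta_j$ in local coordinates along the divisors defining $\Sigma$,
we also find $c\geq0$ such that $w(\Theta_jf)\geq w(f)-c$ for all $f$,
all $j$, and all $w\in\Sigma$. Therefore
$$V_i(h,M)\subset\sum_{j=1}^rV_{i+1}(h',M+c)\,e_j.$$
This completes the induction. Since $V(\Sigma,M)=V_0(1,M)$, the set
$\Sigma$ is bounding.
\end{proof}

\section{Proof of Theorem \ref{T:main1}}

We now combine the two preceding sections. The degree bounds come
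first.

\begin{theorem}\label{T:bound}
Let $X$ be an irreducible affine variety, and let $d,m\geq1$. There is
$N$ such that $\delta^kx_j\in R_N$ for all $k\geq0$ and all $j$,
whenever $\delta$ has degree at most $d$ and is one of the
following:\\
(i) a locally finite derivation of $R$;\\
(ii) $g^*$, where $g\in\Aut(X)$ is locally finite and the number of
components of $G(g)$ divides $m$;\\
(iii) $g^*$, where $X=\A^n$ and $g\in\Aut(\A^n)$ is locally finite.
\end{theorem}

\begin{proof}
The derivations of degree at most $e$ form a closed algebraic subset
of $(R_e)^q$, and so do the endomorphisms of degree at most $e$. In
either set, consider the derivations, respectively the automorphisms,
that admit a bounding set of stable valuations. They are dense in each
irreducible component of their closure. Applying Theorem \ref{T:main3}
to these finitely many components, we obtain $N_e$ such that
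$\delta^kx_j\in R_{N_e}$ for all such $\delta$ and all $k$, $j$.

By Lemma \ref{L:connected}, this settles (i). In case (ii) the same
lemma applies to $g^m\in G(g)^0$, which has degree at most $d^m$. So
$\deg g^{mk}\leq N_{d^m}$ for all $k\geq0$. Since the degree is
submultiplicative, $\deg g^k\leq d^mN_{d^m}$ for all $k\geq0$. In case
(iii) the same argument works with $n!$ in place of $m$, by Theorem
\ref{T:main4}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main1}]
Fix $d$, and take $N$ from Theorem \ref{T:bound} with $m=1$. For
$\delta$ as in that theorem, the span $V_\delta$ of all $\delta^kx_j$
is a $\delta$-stable subspace of $R_N$. Put $r=\dim R_N$.

(i) If $\delta=g^*$, then $\delta$ is bijective on $V_\delta$. So
$\deg g^k\leq N$ holds for negative $k$ too. Among the automorphisms
of degree at most $d$, the locally finite ones are thus defined by the
closed conditions $\delta^kx_j\in R_N$, $k\geq0$.

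(ii) If $g$ is unipotent, then $G(g)$ is connected and $g^*-1$ is
nilpotent on $V_{g^*}$. So the unipotent elements of degree at most
$d$ are defined by the equations $(g^*-1)^rx_j=0$.

(iii) In the same way, the locally finite derivations of degree at
most $d$ are defined by the conditions $\delta^kx_j\in R_N$, and the
locally nilpotent ones by $\delta^rx_j=0$.
\end{proof}

\begin{remark}
The characteristic polynomial of $g^*$ on $V_{g^*}$ vanishes at $g$.
So every locally finite $g\in\Aut(\A^n)$ of degree at most $d$ has a
vanishing polynomial of degree at most $\binom{n+N(n,d)}{n}$. This is
the uniform Cayley--Hamilton theorem mentioned in the introduction.
The bounds for $\A^n$ hold over every field of characteristic zero,
since a finitely generated such field embeds in $\CC$.
\end{remark}

\begin{proof}[Proof of Corollary \ref{C:main}]
(i) Let $N=N(n,d)$. Then $g\in G_V$ for a subspace $V\subset R_N$
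containing the $x_j$. All elements of such a group $G_V$ have degree
at most $N$. So the triples $(V,h,h^{-1})$ with $h\in G_V$ form an
algebraic set, which maps to a finite union of Grassmannians with the
groups $G_V$ as its nonempty fibers. The number of components of these
fibers is bounded by some $c$. With $m=c!$ we get $g^m\in G_V^0$. A
semisimple element of a connected linear algebraic group lies in a
torus, which gives the last assertion.

(ii) If the order of $g$ is prime to $m$, then $g$ is a power of
$g^m$, so it lies in a torus. Faithful torus actions on $\A^3$ are
linearizable, by \cite{BB} in ranks two and three and by \cite{KKMR}
in rank one.
\end{proof}

\section{Proof of Theorem \ref{T:main2}}

In this section $X=\A^n$. We treat automorphisms and derivations
together. For a derivation, a \emph{fixed point} means a zero of the
vector field, the \emph{differential} means its linear part at that
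zero, a function is \emph{fixed} if it is annihilated, and
$GL_n(\CC)$ is replaced by $\gl_n(\CC)$. This is the sense of the last
sentence of Theorem \ref{T:main2}.

For semisimple $h$, let $\TT(h)$ be the set of conjugacy classes of
the differentials of $h$ at its fixed points. This set is nonempty.
For automorphisms this is proved in \cite{FK}. A semisimple derivation
comes from the action of a torus, whose fixed locus has Euler
characteristic one. The set $\TT(h)$ is also finite. Indeed, the
differentials are semisimple, and their eigenvalues are among the
countably many eigenvalues of $h$ on $R$. So their characteristic
polynomial is constant on each irreducible component of the fixed
locus.

\begin{lemma}\label{L:open}
Let $f\in\CC[T]$ have no multiple roots, with $f(0)\neq0$ in the case
of automorphisms. Let $S$ be the set of $h$ of degree at most $d$ with
$f(h)=0$. Then for every semisimple conjugacy class $c$ of matrices,
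the set $\{h\in S\mid c\in\TT(h)\}$ is Zariski open in $S$.
\end{lemma}

\begin{proof}
If $f(0)\neq0$, an endomorphism of $R$ at which $f$ vanishes is
surjective, hence bijective. So in both cases $S$ is an affine
algebraic set. The subset in question is constructible, and it
suffices to show that it is open in the classical topology.

Let $\delta$ be the tautological operator on $\OO(S)\otimes R$. Since
$f(\delta)x_j=0$, this algebra is generated, and hence spanned, by
eigenvectors of $\delta$. Let $p$ be a fixed point of $h\in S$ with
differential in $c$, and let $\mm_p\subset R$ be its maximal ideal.
The maximal ideal of $(h,p)$ is $\delta$-stable. So it contains
eigenvectors $u_1,\dots,u_n$ whose images form a basis of
$\mm_p/\mm_p^2$. Their eigenvalues $\lambda_1,\dots,\lambda_n$ are
those of $c$.

For $h'\in S$ near $h$, the functions $u_j(h',\cdot)$ are coordinates
on a fixed neighborhood of $p$. Their unique common zero $p'$ there
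tends to $p$ as $h'$ tends to $h$. They are eigenvectors of $h'$ with
eigenvalues $\lambda_j$. Hence $p'$ is a fixed point of $h'$, and the
differential at $p'$ lies in $c$.
\end{proof}

\begin{theorem}\label{T:type}
Let $\TT$ be a finite set of semisimple conjugacy classes in
$GL_n(\CC)$, and let $Z(\TT)$ be the set of semisimple $h$ with
$\TT(h)\subset\TT$. Then\\
(i) For every $d$ there is a polynomial $f$ without multiple roots
such that $f(h)=0$ for all $h\in Z(\TT)$ of degree at most $d$;\\
(ii) $Z(\TT)$ is closed.
\end{theorem}

\begin{proof}
(i) Take $N$ from Theorem \ref{T:bound}. Let $\Lambda$ be the finite
set of products of at most $N$ eigenvalues of classes in $\TT$,
including the empty product. For derivations, take sums instead. As in
\cite{FM1}, put $f=\prod_{\lambda\in\Lambda}(T-\lambda)$.

Let $h\in Z(\TT)$ have degree at most $d$, and let $p$ be a fixed
point of $h$. There is an $h$-stable subspace $V\subset R_N$
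containing the $x_j$. The map $V\to R/\mm_p^{N+1}$ is injective and
equivariant, and the eigenvalues of $h$ on $R/\mm_p^{N+1}$ lie in
$\Lambda$. Since $h$ is diagonalizable on $V$, we get $f(h)=0$.

(ii) By (i), the elements of $Z(\TT)$ of degree at most $d$ lie in the
closed set $S$ of Lemma \ref{L:open}. All elements of $S$ are
semisimple. So $S\setminus Z(\TT)$ is the union of the sets
$\{h\in S\mid c\in\TT(h)\}$ over $c\notin\TT$, and these sets are
open.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main2}]
The set $\TT(g)$ is a conjugacy invariant. So Theorem \ref{T:type}
gives $\overline C\subset Z(\TT(g))$, and (i) follows.

(ii) A linear element of $Z(\TT(g))$ is its own differential at the
origin, so its class belongs to $\TT(g)$. Conversely, move a fixed
point of $g$ to the origin and conjugate by the homothety of ratio
$t$. The resulting elements $t^{-1}g(tx)$ have bounded degree and tend
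to the differential as $t\to0$. So $\overline C$ contains every class
in $\TT(g)$.

(iii) Here $\TT(g)$ consists of the class of $g$ alone. Let
$h\in\overline C$, and let $p$ be a fixed point of $h$. The
differential at $p$ is conjugate to $g$. If $h$ fixed a nonconstant
$u\in R$, the differential would fix the initial form of $u-u(p)$ at
$p$, and $g$ would fix a nonconstant monomial. So the diagonalizable
algebraic group generated by $h$ (by $\exp(\CC h)$ for a derivation)
has a fixed point and only constant invariants. By Luna's slice
theorem \cite{Lu}, such an action on a smooth affine variety is
isomorphic to the tangent representation at the fixed point. Hence $h$
is conjugate to $g$, and $C=\overline C$.
\end{proof}

\end{document}
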